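\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{expl}[thm]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathcal A}
\newcommand{\X}{\boldsymbol X}
\newcommand{\sff}{\mathsf f}
\newcommand{\sfG}{\mathsf G}
\newcommand{\dif}{\mathrm d}
\newcommand{\id}{\mathrm{id}}

\title[A converse to Lyons' theorem]{A converse to Lyons' theorem and the classification of transfer principles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
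A rough path provides a way of solving $\dif Y=f(Y)\,\dif X$ for every smooth $f$. We determine to what extent this is the only way. A \emph{solution theory} is any rule that assigns continuous local flows to smooth vector fields, in all dimensions, compatibly with affine maps; no estimate, expansion or approximation scheme is assumed. We prove that a solution theory is determined by the iterated integrals that it produces. It is given by a geometric rough path if and only if it obeys the chain rule, uses boundedly many derivatives of the vector fields, and has solutions of finite $p$-variation for some $p$. None of these three conditions can be dropped. It is given by a branched $p$-rough path if and only if the lifespans for $\lambda f$ are at least of order $\lambda^{-p}$. On manifolds with a connection the same criterion classifies all transfer principles. For torsion-free connections and multidimensional drivers, the transfer principle is unique precisely when $p<3$. Finally, the signature determines the theory even when the axioms only hold almost surely, which yields a characterisation of It\^o calculus on manifolds.
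\end{abstract}

\maketitle

\section*{Introduction}

Lyons' theory of rough paths \cite{Lyo98} solves the equation
\begin{equation}\label{eq:CDE}
\dif Y=\sum_{a=1}^d f_a(Y)\,\dif X^a
\end{equation}
for signals $X$ that are too irregular for classical integration. One chooses values for finitely many iterated integrals of $X$, subject to algebraic and analytic constraints, and this one choice produces solutions for all sufficiently smooth vector fields in all dimensions. If the chosen integrals satisfy integration by parts, the rough path is called \emph{geometric}. The solutions then obey the chain rule, and the theory passes to manifolds without further structure.

It\^o calculus does not obey the chain rule. Its pathwise generalisation is Gubinelli's theory of \emph{branched} rough paths \cite{Gub10,HK15}, in which the iterated integrals are indexed by trees. To move a calculus of this kind to a manifold one needs a connection and a rule for using it, called a \emph{transfer principle}. \'Emery formulated such a rule for semimartingales \cite{E89,E90}, and it was extended to $p$-rough paths with $p<3$ in \cite{ABCF22}. Ferrucci \cite{Fer25} went on to arbitrary $p$, treating integrals against branched rough paths equipped with a bracket extension, and equations driven by quasi-geometric ones. Other constructions use planar trees \cite{CEMM20,KL23}, a reduction to the geometric case \cite{BC19,BFT26}, or higher-order variation \cite{Con26}.

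These results all show that certain data suffice to build a calculus. They leave open whether the data are necessary. Could there be a consistent way of solving \eqref{eq:CDE} that does not come from a rough path? Are branched rough paths the right general setting for non-geometric calculus, a question which goes back to \cite{Lyo98} and is the point of departure of \cite{Fer25}? How many transfer principles are there? In stochastic integration the analogous question is settled by the Bichteler--Dellacherie theorem \cite{Bic81}, according to which every good integrator is a semimartingale.

The purpose of this article is to answer these questions for differential equations. We start from a bare rule that assigns to each $f=(f_1,\dots,f_d)$ a continuous local flow. Our only requirement is that an affine map which relates two families of vector fields should map solutions to solutions. We call such a rule a \emph{solution theory}. The equations for the iterated integrals are among those that it solves, so it has a \emph{signature}, and we show in Theorem~\ref{thm:rigid} that the signature determines the whole theory. This needs no assumption on the modulus of continuity of the solutions.

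Our two main results then identify the theories that come from rough paths. Theorem~\ref{thm:geometric} is a converse to Lyons' theorem with purely qualitative hypotheses: \emph{a solution theory is given by a geometric rough path if and only if it obeys the chain rule, has finite order, and has solutions of finite $p$-variation for some $p$}. Here finite order means that there is a $k$, independent of the dimension, such that vector fields which are small in $C^k$ do not move points far. Theorem~\ref{thm:branched} dispenses with the chain rule and identifies the exponent exactly: \emph{branched $p$-rough paths are in bijection with the solution theories in which the lifespan for $\lambda f$ is at least of order $\lambda^{-p}$}. The same theorem holds on manifolds with a connection, once the Butcher group is replaced by a larger group that also records curvature and torsion. The transfer principles for a branched rough path are therefore its lifts to this group. For torsion-free connections and $d\ge2$ there is exactly one lift if and only if $p<3$, which is the range of \cite{E90,ABCF22}.

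The closest earlier result that we know of is the theorem of McLachlan, Modin, Munthe-Kaas and Verdier \cite{MMMV16} that affine equivariant numerical integrators have B-series expansions. Our naturality axiom is theirs. They assume smooth dependence on the vector field and describe a formal Taylor series, whereas we assume only continuity of each flow and determine the flow itself. Bailleul and Diehl \cite{BD15} recover a rough path from a flow that is already known to solve a rough differential equation. Kern and Lyons \cite{KL23} describe the algebraic data from which such flows can be built, and Chevyrev and Ferrucci \cite{CF26} classify the local rough path lifts of fractional Brownian motion. We also borrow several classical ideas: Butcher's tree-indexed system \cite{But72}, normal coordinates as a tool for natural operators \cite{KMS93}, comparison with a nilpotent model in the manner of Rothschild and Stein \cite{RS76}, the special curve lemma \cite{KM97}, and Sussmann's product expansion \cite{Sus86}.

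The article is organised as follows. Section~\ref{sec:back} fixes notation, and Section~\ref{sec:univ} constructs the system whose solution is the signature. Solution theories are introduced in Section~\ref{sec:theories} and shown to be determined by their signatures in Section~\ref{sec:rigid}. Section~\ref{sec:branched} characterises branched rough paths and their transfer principles, and Section~\ref{sec:geometric} characterises geometric rough paths. Section~\ref{sec:random} treats random theories, and Section~\ref{sec:concl} lists some remaining problems.

\section{Background on systems and branched rough paths}\label{sec:back}

We fix $d\ge1$ and $T>0$, and write $\Delta_T=\{(s,t):0\le s\le t\le T\}$. Manifolds are smooth, second countable and finite-dimensional, and dimension zero is allowed.

\subsection{Systems, morphisms and families}
A \emph{system} $\Sigma=(M,\nabla,f)$ consists of a manifold $M$, a connection $\nabla$ on $TM$, and smooth vector fields $f_1,\dots,f_d$. We write $\lambda\Sigma=(M,\nabla,\lambda f)$. In a chart $\nabla_vw=Dw(v)+\Gamma(v,w)$, and we then denote the system by $(W,\Gamma,f)$, with $W$ open in a vector space. A \emph{morphism} $\varphi\colon\Sigma\to\Sigma'$ is a smooth map that relates the vector fields and is affine, which in charts reads
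\begin{equation}\label{eq:morphism}
D\varphi\, f_a=f_a'\circ\varphi,\qquad D^2\varphi(v,w)+\Gamma'(\varphi)(D\varphi\,v,D\varphi\,w)=D\varphi\,\Gamma(v,w).
\end{equation}
Morphisms map geodesics to geodesics, so that $\varphi\circ\exp_y=\exp_{\varphi(y)}\circ\,T_y\varphi$.

We consider three \emph{classes} of systems. The \emph{flat} class consists of the systems on open subsets of vector spaces with $\Gamma=0$. The \emph{torsion-free} class consists of those whose connection has no torsion, and the \emph{general} class consists of all systems. Unless stated otherwise, one class is fixed and all systems belong to it. A reader interested only in equations on $\R^n$ may set $\Gamma=0$ throughout.

A \emph{family} of systems $\Sigma_u=(W_u,\Gamma_u,f_u)$ is given by smooth functions $\Gamma_u(x)$, $f_u(x)$ on an open set $\{(x,u):x\in W_u\}$ of a product of two vector spaces. Its \emph{total system} lives on this open set and has
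\[
f(x,u)=(f_u(x),0),\qquad \Gamma(x,u)\big((v,\dot u),(v',\dot u')\big)=(\Gamma_u(x)(v,v'),0).
\]
The total system belongs to the same class, and the inclusion of each slice $\Sigma_u$ is a morphism. The following is a form of the special curve lemma of \cite{KM97}.

\begin{lem}[Gluing]\label{lem:glue}
Let $(B,\Gamma,f)$ and $(B,\Gamma^j,f^j)$, $j\ge1$, be systems on an open ball $B$ such that $\|(\Gamma^j-\Gamma,f^j-f)\|_{C^j(B)}\le2^{-j^2}$. There is a family on $B$, with parameter $u\in\R$, that equals the first system at $u=0$ and the $j$-th system at $u=2^{-j}$.
\end{lem}
\begin{proof}
Take $\chi\in C_c^\infty((3/4,5/4))$ with $\chi(1)=1$. Set $f_u=f+\sum_j\chi(2^ju)(f^j-f)$, and define $\Gamma_u$ in the same way. The functions $\chi(2^j\cdot)$ have disjoint supports. For $j\ge m$ the $j$-th term has $C^m$ norm $O(2^{jm-j^2})$, so the sum is smooth.
\end{proof}

\subsection{Branched rough paths and the sewing of flows}
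A \emph{control} will be a function $\omega(s,t)=\kappa(t)-\kappa(s)$, with $\kappa$ continuous and strictly increasing. This loses no generality, since a control $\omega'$ in the usual sense is dominated by the one with $\kappa(t)=t+\omega'(0,t)$. The choice $\omega(s,t)=t-s$ gives the H\"older setting.

Trees are rooted and non-planar, with vertices labelled in $\{1,\dots,d\}$. We write $|\tau|$ for the number of vertices of $\tau$ and $\mathcal N(\tau)$ for the order of its automorphism group. The tree $[\tau_1\cdots\tau_k]_a$ is obtained by joining $\tau_1,\dots,\tau_k$ to a new root labelled $a$. A collection of numbers $z=(z^\tau)_{|\tau|\le N}$ is extended multiplicatively to forests. These collections form the truncated \emph{Butcher group} under the law
\begin{equation}\label{eq:CK}
(z*w)^\tau=\sum z^{\tau_{(1)}}w^{\tau_{(2)}}.
\end{equation}
The sum is over admissible cuts, including the trivial and total ones; $\tau_{(1)}$ is the forest above the cut and $\tau_{(2)}$ is the tree, possibly empty, below it.

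Let $p\ge1$ and $N=\lfloor p\rfloor$. A \emph{branched $p$-rough path} controlled by $\omega$ is a continuous map $\X$ from $\Delta_T$ to this group with $\X_{st}=\X_{su}*\X_{ut}$ and $|\X^\tau_{st}|\lesssim\omega(s,t)^{|\tau|/p}$. The rough differential equation (RDE) \eqref{eq:CDE} is understood through Davie's expansion \cite{Dav08,HK15}
\begin{equation}\label{eq:davie}
Y_t=Y_s+\sum_{|\tau|\le N}\frac{\X^\tau_{st}}{\mathcal N(\tau)}F_\tau(Y_s)+O\big(\omega(s,t)^{(N+1)/p}\big),\qquad F_{[\tau_1\cdots\tau_k]_a}=D^kf_a(F_{\tau_1},\dots,F_{\tau_k}).
\end{equation}
The tree-indexed iterated integrals of piecewise linear paths in $\R^d$ fill out a closed subgroup $H_N$ of the Butcher group. It is a copy of the free step-$N$ nilpotent group, its Lie algebra is generated by the one-vertex trees, and it is diffeomorphic to a vector space. We call $\X$ \emph{geometric} if it takes values in $H_N$; these are the weakly geometric rough paths of \cite{FV10}, see \cite[\S4.1]{HK15}.

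We shall use the nonlinear sewing lemma \cite{Dav08}, \cite[\S2]{Bai15} in the following form. It is stated there for $\omega(s,t)=t-s$, to which the general case reduces by the time change $\kappa$.

\begin{lem}[Sewing of flows]\label{lem:sew}
Let $\alpha,C,\varepsilon_0>0$ and $\theta>1$. Let $\mu_{st}\colon\R^n\to\R^n$ be $C^2$ maps, defined for $\omega(s,t)\le\varepsilon_0$ and continuous in $(s,t)$, such that
\[
\|\mu_{st}-\id\|_{C^2}\le C\omega(s,t)^\alpha,\qquad\|\mu_{ut}\circ\mu_{su}-\mu_{st}\|_{C^1}\le C\omega(s,t)^\theta\quad(s\le u\le t).
\]
There is a jointly continuous flow $(\Phi_{st})_{(s,t)\in\Delta_T}$, uniformly Lipschitz in space, such that $\|\Phi_{st}-\mu_{st}\|_\infty\le L\omega(s,t)^\theta$ for $\omega(s,t)\le\varepsilon$. The constants $\varepsilon,L>0$ depend only on $\alpha,C,\varepsilon_0,\theta$. Every continuous path with $|Y_t-\mu_{st}(Y_s)|\lesssim\omega(s,t)^\theta$ satisfies $Y_t=\Phi_{st}(Y_s)$.
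\end{lem}

\section{The universal system}\label{sec:univ}

In this section we construct, for each class, a polynomial system that approximates every other system to a given order. In normal coordinates centred at $y\in M$, a system is defined on a neighbourhood of $0\in T_yM$ and satisfies $\Gamma(x)(x,x)=0$. Its Taylor series
\begin{equation}\label{eq:taylor}
f_a(x)\sim\sum_{k\ge0}\frac1{k!}\sff_{a,k}(x,\dots,x),\qquad\Gamma(x)(v,w)\sim\sum_{k\ge0}\frac1{k!}\sfG_k(x,\dots,x;v,w)
\end{equation}
equip $T_yM$ with the following structure.

\begin{defn}[Jet algebra]
A \emph{jet algebra} is a vector space with multilinear operations $\sff_{a,k}(x_1,\dots,x_k)$ and $\sfG_k(x_1,\dots,x_k;v,w)$, for $k\ge0$ and $1\le a\le d$, that are symmetric in $x_1,\dots,x_k$ and satisfy $\sfG_k(x,\dots,x;x,x)=0$. In the torsion-free class we also require symmetry in $(v,w)$, and in the flat class we require $\sfG_k=0$.
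\end{defn}

Let $\A$ be the initial jet algebra. It is spanned by the formal expressions built from the constants $\sff_{a,0}$ using the operations, modulo multilinearity and the stated identities. We grade it by the number of symbols $\sff$ in an expression, so that $\A=\bigoplus_{j\ge1}\A^j$ and $\A^1=\R^d$. Each $\A^j$ is finite-dimensional, because each $\sfG_k$ has at least two arguments. We write $z^j$ for the component of $z$ in $\A^j$, and $\delta_\lambda$ for the linear map that multiplies $\A^j$ by $\lambda^j$. The space $\A_N=\bigoplus_{j\le N}\A^j$ will be regarded both as a subspace and as a quotient algebra of $\A$.

Given a system and a point $y$, let $F_y\colon\A\to T_yM$ be the unique homomorphism. The vector fields $y\mapsto F_y(z)$ are smooth, and the \emph{Euler map}
\[
E^\Sigma(y,z)=\exp_yF_y(z)
\]
is smooth on its domain, an open neighbourhood of $M\times\{0\}$ in $M\times\A_N$. A morphism $\varphi$ is linear in normal coordinates, so $T_y\varphi$ is a homomorphism of jet algebras and $T_y\varphi\circ F_y=F_{\varphi(y)}$. Hence
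\begin{equation}\label{eq:Enat}
\varphi(E^\Sigma(y,z))=E^{\Sigma'}(\varphi(y),z),\qquad E^{\lambda\Sigma}(y,z)=E^\Sigma(y,\delta_\lambda z),
\end{equation}
where in the first identity the right side is defined whenever the left side is.

In the quotient algebra $\A_N$ the series \eqref{eq:taylor} are finite. They define a polynomial system
\[
U_N=(\A_N,\Gamma^U,f^U),
\]
which we call the \emph{universal system}. Its coordinates are normal at $0$ and its jet algebra there is $\A_N$, so that $E^{U_N}(0,w)=w$. By construction, the truncation $U_{N+1}\to U_N$ and the dilation $\delta_\lambda\colon U_N\to\lambda U_N$ are morphisms.

\begin{prop}[The group $G_N$]\label{prop:group}
The product $z\star w=E^{U_N}(z,w)$ is defined for all $z,w\in\A_N$ and makes $\A_N$ into a Lie group $G_N$ with identity $0$. Each left translation $L_z$ is a morphism $U_N\to U_N$. Dilations and truncations are group homomorphisms, and $(z\star w)^j-z^j-w^j$ is a polynomial in the components of $z,w$ of degree less than $j$.
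\end{prop}
\begin{proof}
The degree $j$ component of $\Gamma^U(z)(v,w)$ involves only components of degree less than $j$. The geodesic equation is therefore solved by successive integrations, and $\exp_z v$ is globally defined and polynomial.

For $w\in\A^j$, the morphism $\delta_\lambda$ gives $\delta_\lambda F_z(w)=\lambda^jF_{\delta_\lambda z}(w)$, where $F$ refers to $U_N$. If $j>N$, then
\[
F_z(w)=\lambda^j\delta_\lambda^{-1}F_{\delta_\lambda z}(w)\longrightarrow0\qquad(\lambda\to0),
\]
so $F_z(w)=0$. Thus $F_z$ descends to a homomorphism from the quotient $\A_N$ to the jet algebra at $z$. The system $U_N$ is real analytic, so in normal coordinates at $z$ it is the sum of its Taylor series near $0$. It follows that $L_z=\exp_z\circ F_z$ satisfies \eqref{eq:morphism} near $0$. Since $L_z$ is polynomial, it satisfies \eqref{eq:morphism} everywhere.

Applying \eqref{eq:Enat} to $L_z$ gives associativity. Applying it to dilations and truncations shows that they are homomorphisms. The smooth function $(z\star w)^j$ is homogeneous of degree $j$ under dilations, and hence polynomial. Together with $z\star0=z$ and $0\star w=w$, this gives the last claim, and with it the existence of polynomial inverses.
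\end{proof}

Since $T_0L_z=F_z$, the left-invariant vector fields on $G_N$ are the fields $z\mapsto F_z(w)$. These include the $f^U_a$.

\begin{expl}[The flat class]\label{ex:flat}
Here $\A$ has the trees as a basis, with $\sff_{a,k}(\tau_1,\dots,\tau_k)=[\tau_1\cdots\tau_k]_a$, and $F_y(\tau)=F_\tau(y)$. Write $z=\sum z^\tau\tau/\mathcal N(\tau)$. In these coordinates $U_N$ is the system of iterated integrals
\begin{equation}\label{eq:treesystem}
\dif z^{[\tau_1\cdots\tau_k]_a}=z^{\tau_1}\cdots z^{\tau_k}\,\dif X^a,
\end{equation}
and $E(Y_s,\X_{st})$ is the main term of \eqref{eq:davie}. The map $w\mapsto z*w$ of \eqref{eq:CK} is affine. It preserves \eqref{eq:treesystem}, because a non-total cut of $[\tau_1\cdots\tau_k]_a$ is the same as a cut of the forest $\tau_1\cdots\tau_k$. By \eqref{eq:Enat}, $z*w=z*E(0,w)=E(z,w)$. So $G_N$ is the truncated Butcher group.
\end{expl}

The next lemma turns the remainder of the Euler expansion into a coordinate of an auxiliary system. This will allow us to deduce error estimates from continuity alone.

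\begin{lem}[The remainder family]\label{lem:remainder}
Let $\Sigma=(W,\Gamma,f)$ be a system in normal coordinates at $y$, with $W\subseteq T_yM$, and let $N\ge1$. For $\lambda\in\R$ define a linear map
\[
\psi_\lambda\colon\A_N\times T_yM\to T_yM,\qquad\psi_\lambda(z,r)=F_y(\delta_\lambda z)+\lambda^Nr.
\]
There is a family $\Theta_\lambda$ on $\psi_\lambda^{-1}(W)$ for which the following maps are morphisms:
\[
(z,r)\mapsto z\colon\ \Theta_\lambda\to U_N,\qquad\psi_\lambda\colon\ \Theta_\lambda\to\lambda\Sigma,\qquad z\mapsto(z,0)\colon\ U_N\to\Theta_0.
\]
\end{lem}
\begin{proof}
Let $\lambda\neq0$, $\xi=(z,r)$, and let $\zeta,\zeta'$ be tangent vectors with first components $v,v'$. Put
\begin{align*}
f^\lambda_a(\xi)&=\Big(f^U_a(z),\ \lambda^{-N}\big[\lambda f_a(\psi_\lambda\xi)-F_y\delta_\lambda f^U_a(z)\big]\Big),\\
\Gamma^\lambda(\xi)(\zeta,\zeta')&=\Big(\Gamma^U(z)(v,v'),\ \lambda^{-N}\big[\Gamma(\psi_\lambda\xi)(\psi_\lambda\zeta,\psi_\lambda\zeta')-F_y\delta_\lambda\Gamma^U(z)(v,v')\big]\Big).
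\end{align*}
The first two maps in the statement are then morphisms.

We claim that both square brackets are $O(\lambda^{N+1})$. We have $\psi_\lambda=O(\lambda)$, so deleting the $\lambda^N$ term of $\psi_\lambda$ changes the brackets by $O(\lambda^{N+1})$. After deleting it, expand $f_a$ and $\Gamma$ as in \eqref{eq:taylor}. Since $F_y$ is a homomorphism,
\[
\lambda\,\sff_{a,k}(F_y\delta_\lambda z,\dots,F_y\delta_\lambda z)=F_y\delta_\lambda\sff_{a,k}(z,\dots,z),
\]
and the same holds for $\sfG_k$ without the factor $\lambda$. The terms of degree at most $N$ therefore cancel, and all others are $O(\lambda^{N+1})$. This proves the claim.

The brackets are smooth in all variables. Consequently $f^\lambda$ and $\Gamma^\lambda$ extend smoothly to $\lambda=0$, where their second components vanish. The remaining assertions follow.
\end{proof}

\begin{cor}[The Euler map is almost an action]\label{cor:action}
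In any chart, as $\lambda\to0$,
\[
E\big(E(y,\delta_\lambda z),\delta_\lambda w\big)-E\big(y,\delta_\lambda(z\star w)\big)=O(\lambda^{N+1}).
\]
The estimate also holds for the first derivatives in $y$, and is locally uniform in $y$ and $z,w\in G_N$.
\end{cor}
\begin{proof}
Fix $y,z,w$. By \eqref{eq:Enat}, $E^{\Theta_0}((z,0),w)=(z\star w,0)$. The Euler map of the total system is smooth and restricts to those of the slices. So for small $\lambda$ we have $E^{\Theta_\lambda}((z,0),w)=(z\star w,r_\lambda)$ with $r_\lambda\to0$. Applying $\psi_\lambda$ and \eqref{eq:Enat} shows that the difference in the statement is $o(\lambda^N)$. This difference is smooth in $(y,z,w,\lambda)$, so Taylor's theorem in $\lambda$ gives the result.
\end{proof}

\section{Solution theories and their signatures}\label{sec:theories}

A \emph{local flow} on $M$ is a continuous map $(s,t,y)\mapsto\Phi_{st}(y)\in M$, defined on a relatively open subset of $\Delta_T\times M$ containing all $(s,s,y)$, such that $\Phi_{ss}=\id$ and
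\[
\Phi_{st}(y)=\Phi_{ut}(\Phi_{su}(y))\qquad(s\le u\le t),
\]
each side being defined exactly when the other is. We call $t\mapsto\Phi_{st}(y)$ the \emph{solution} from $(s,y)$. It \emph{survives} until $t$ if $\Phi_{st}(y)$ is defined.

\begin{defn}[Solution theory]\label{def:theory}
A \emph{solution theory} on a class of systems assigns to each system $\Sigma$ a local flow $\Phi^\Sigma$ on its manifold, subject to the following axiom.
\begin{description}
\item[Naturality] If $\varphi\colon\Sigma\to\Sigma'$ is a morphism and $\Phi^\Sigma_{st}(y)$ is defined, then so is $\Phi^{\Sigma'}_{st}(\varphi(y))$, and it equals $\varphi(\Phi^\Sigma_{st}(y))$.
\end{description}
\end{defn}

In the flat class, naturality expresses familiar properties of \eqref{eq:CDE}. The equation is local and is invariant under affine changes of variable, a closed subsystem can be solved on its own, and invariant affine subspaces are preserved. The definition mentions neither a driving signal nor any regularity in $f$.

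\begin{lem}[Elementary properties]\label{lem:basic}
Let $\Phi$ be a solution theory.
\begin{enumerate}
\item[(a)] A solution that does not survive until $T$ eventually leaves every compact set.
\item[(b)] Let the morphism $\varphi\colon\Sigma\to\Sigma'$ be an embedding, and suppose that the solution from $(s,\varphi(y))$ survives until $t$. If $\varphi(M)$ is closed, or contains this solution on $[s,t]$, then the solution from $(s,y)$ survives until $t$.
\item[(c)] For a family of systems, $(s,t,y,u)\mapsto\Phi^{\Sigma_u}_{st}(y)$ is continuous and has open domain.
\item[(d)] If $f=0$, all solutions are constant and survive until $T$.
\item[(e)] Two local flows on $M$ are equal if every point has a neighbourhood on which they agree for all sufficiently small $t-s$.
\end{enumerate}
\end{lem}
\begin{proof}
For a compact set $K$, openness of the domain gives an $\varepsilon>0$ such that all solutions starting in $K$ survive for a time $\varepsilon$, or until $T$. With the flow property this proves (a). In (b), the solution from $(s,y)$ stays in the preimage of the other solution's trajectory on $[s,t]$. This preimage is compact, so (a) applies. By (b) and naturality, the flows of the $\Sigma_u$ are the restrictions of the flow of the total system, which gives (c). For (d), the inclusion of a point is a morphism. For (e), cover a compact trajectory of either flow by finitely many of the neighbourhoods and use the flow property.
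\end{proof}

In particular, the solutions of the restriction of $\Sigma$ to an open set are those of $\Sigma$, stopped when they exit this set. We refer to this as \emph{locality}.

\begin{expl}[Limits]\label{ex:limits}
The ordinary differential equations driven by a smooth path in $\R^d$ form a solution theory. Now let $\Phi^i$ be any sequence of solution theories. Suppose that for each $\Sigma$ there is a local flow $\Phi^\Sigma$ such that, on each compact subset of its domain, $\Phi^{i,\Sigma}$ is eventually defined and converges uniformly to $\Phi^\Sigma$. Then $\Phi$ is a solution theory. Indeed, the identity in the naturality axiom passes to the limit for as long as both sides are defined, and (a), which holds for every local flow, takes care of survival. Thus any approximation procedure that converges in this sense for all smooth vector fields produces a solution theory.
\end{expl}

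\begin{prop}[The signature]\label{prop:signature}
For every solution theory and every $N$, the element
\[
S^{\le N}_{st}=\Phi^{U_N}_{st}(0)\in G_N
\]
is defined and continuous on all of $\Delta_T$. These elements are consistent under truncation and satisfy Chen's identity $S^{\le N}_{st}=S^{\le N}_{su}\star S^{\le N}_{ut}$.
\end{prop}
\begin{proof}
Apply Lemma~\ref{lem:basic}(c,d) to the family $\lambda U_N$. By compactness of $\Delta_T$, there is a $\lambda>0$ for which all solutions of $\lambda U_N$ starting at $0$ survive until $T$. The same then holds for $U_N$, since $\delta_\lambda$ is an isomorphism. Consistency is naturality under truncation. With $z=S^{\le N}_{su}$, naturality under $L_z$ gives $S^{\le N}_{st}=\Phi^{U_N}_{ut}(L_z0)=L_zS^{\le N}_{ut}$.
\end{proof}

We call $S=(S^j)_{j\ge1}$ the \emph{signature} of the theory. Its first level $S^1$ consists of the increments of a continuous path in $\R^d$, which plays the role of $X$ in \eqref{eq:CDE}. In the flat class we write $S^\tau$ for its tree coordinates.

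\section{A solution theory is determined by its signature}\label{sec:rigid}

We first show that the signature determines the expansion of solutions for weak vector fields.

\begin{prop}[Expansion in the amplitude]\label{prop:expansion}
For every solution theory, system $\Sigma$, point $y$, $(s,t)\in\Delta_T$ and $N\ge1$, we have in any chart
\[
\Phi^{\lambda\Sigma}_{st}(y)=E^\Sigma\big(y,\delta_\lambda S^{\le N}_{st}\big)+o(\lambda^N)\qquad(\lambda\to0).
\]
\end{prop}
\begin{proof}
We use the three morphisms of Lemma~\ref{lem:remainder}. By the third, the solution of $\Theta_0$ from $(s,(0,0))$ is $(S^{\le N}_{st},0)$. By Lemma~\ref{lem:basic}(c) and the first, the corresponding solution of $\Theta_\lambda$ survives until $t$ for small $\lambda$, and equals $(S^{\le N}_{st},r_\lambda)$ with $r_\lambda\to0$. By the second, in normal coordinates at $y$,
\[
\Phi^{\lambda\Sigma}_{st}(y)=F_y\big(\delta_\lambda S^{\le N}_{st}\big)+\lambda^Nr_\lambda.\qedhere
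\]
\end{proof}

For smooth vector fields this expansion need not converge. The next proof shows that it converges for polynomial systems over short times, and that this is enough.

\begin{thm}[Rigidity]\label{thm:rigid}
Two solution theories on the same class that have the same signature are equal.
\end{thm}
\begin{proof}
Let $\Phi$ and $\Psi$ be the two theories. We proceed in three steps.

\emph{Step 1: holomorphic dependence on the amplitude.} Let $\Sigma=(V,\Gamma,f)$ be a polynomial system on a vector space $V$. Extend $\Gamma$ and $f$ to complex polynomials on the complexification $V_\C$. For $\lambda\in\C$, regard $\Sigma_\lambda=(V_\C,\Gamma,\lambda f)$ as a real system. For real $\lambda$, the inclusion $V\to V_\C$ is a morphism $\lambda\Sigma\to\Sigma_\lambda$.

For $(\lambda,h)\in\C^2$, define a system $\Sigma_{\lambda,h}$ on $V_\C\times V_\C$ by
\begin{align*}
f^{\lambda,h}_a(x,r)&=\Big(\lambda f_a(x),\ \frac{(\lambda+h)f_a(x+hr)-\lambda f_a(x)}h\Big),\\
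\Gamma^{h}(x,r)\big((v,w),(v',w')\big)&=\Big(\Gamma(x)(v,v'),\ \frac{\Gamma(x+hr)(v+hw,v'+hw')-\Gamma(x)(v,v')}h\Big).
\end{align*}
The quotients are polynomials, so this is a family that includes $h=0$. The linear maps $(x,r)\mapsto x$ and $(x,r)\mapsto x+hr$ are morphisms from $\Sigma_{\lambda,h}$ to $\Sigma_\lambda$ and to $\Sigma_{\lambda+h}$ respectively.

Let $K\subset V$ be compact. By Lemma~\ref{lem:basic}(c) there is an $\varepsilon>0$ such that
\[
(x(\lambda,h),r(\lambda,h))=\Phi^{\Sigma_{\lambda,h}}_{st}(y,0)
\]
is defined and continuous for $y\in K$, $t-s\le\varepsilon$, $|\lambda|\le2$ and $|h|\le1$. Put $g(\lambda)=\Phi^{\Sigma_\lambda}_{st}(y)$. Naturality gives $g(\lambda)=x(\lambda,h)$ and $g(\lambda+h)=x(\lambda,h)+h\,r(\lambda,h)$. Therefore
\[
\frac{g(\lambda+h)-g(\lambda)}h=r(\lambda,h)\longrightarrow r(\lambda,0)\qquad(h\to0\text{ in }\C),
\]
and $g$ is holomorphic on $\{|\lambda|<2\}$.

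\emph{Step 2: polynomial systems.} Decrease $\varepsilon$ so that Step 1 applies to both theories, and so that in both of them the solutions of $\Sigma$ starting in $K$ survive for a time $\varepsilon$. By Proposition~\ref{prop:expansion}, the holomorphic functions $\Phi^{\Sigma_\lambda}_{st}(y)$ and $\Psi^{\Sigma_\lambda}_{st}(y)$ differ by $o(\lambda^N)$ along the real axis, for every $N$. They are therefore equal. Taking $\lambda=1$ gives $\Phi^\Sigma_{st}(y)=\Psi^\Sigma_{st}(y)$ for $y\in K$ and $t-s\le\varepsilon$. By Lemma~\ref{lem:basic}(e), $\Phi^\Sigma=\Psi^\Sigma$.

\emph{Step 3: smooth systems.} Let $\Sigma$ be arbitrary, and let $B$ be an open ball whose closure lies in a chart, which we take to be affine in the flat class. By the Weierstrass theorem there are polynomial systems $\Sigma^j$ of the same class within $2^{-j^2}$ of $\Sigma$ in $C^j(B)$. By Step 2 and locality, the two theories agree on each $\Sigma^j|_B$. Lemma~\ref{lem:glue} places these systems and $\Sigma|_B$ in one family. By Lemma~\ref{lem:basic}(c) we may let $j\to\infty$, and the theories agree on $\Sigma|_B$ wherever both flows are defined. Locality and Lemma~\ref{lem:basic}(e) now give $\Phi^\Sigma=\Psi^\Sigma$.
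\end{proof}

\section{A characterisation of branched rough paths and their transfer principles}\label{sec:branched}

Fix $p\ge1$ and a control $\omega$, and put $N=\lfloor p\rfloor$ and $\theta=(N+1)/p>1$.

\begin{defn}[Rough paths in $G_N$]
A \emph{$p$-rough path in $G_N$} is a continuous map $\X\colon\Delta_T\to G_N$ such that $\X_{st}=\X_{su}\star\X_{ut}$ and $|\X^j_{st}|\lesssim\omega(s,t)^{j/p}$ for $j\le N$. A continuous path $Y$ in $M$ \emph{solves the RDE} for $\Sigma$ driven by $\X$ if, on each compact time interval and for small $t-s$,
\[
\operatorname{dist}\big(Y_t,E^\Sigma(Y_s,\X_{st})\big)\lesssim\omega(s,t)^\theta,
\]
where the distance is that of any Riemannian metric.
\end{defn}

By Example~\ref{ex:flat}, in the flat class these are the usual branched rough paths and their RDEs. The property that will single them out is the following.

\begin{defn}[Lifespan property]
A solution theory has the \emph{$p$-lifespan property} if for every system $\Sigma$ and point $y$ there is a $c>0$ such that, for $\lambda>0$, the solution of $\lambda\Sigma$ from $(s,y)$ survives until $t$ whenever $\lambda^p\omega(s,t)\le c$.
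\end{defn}

No uniformity of $c$ in $\Sigma$ or $y$ is required. We begin with the direct theorem, which is proved in the usual way.

\begin{prop}[RDEs form a solution theory]\label{prop:RDE}
Let $\X$ be a $p$-rough path in $G_N$. The RDEs driven by $\X$ have unique maximal solutions, and these form a solution theory $\Phi^{\X}$ with the $p$-lifespan property. Its signature satisfies $S^{\le N}=\X$, and $|S^j_{st}|\lesssim\omega(s,t)^\theta$ for each $j>N$.
\end{prop}
\begin{proof}
Given $\Sigma$ and $y$, work in a chart and multiply $\Gamma$ and $f$ by a cutoff function equal to $1$ near $y$. This gives a compactly supported system on $\R^n$. For this system, $\mu_{st}=E(\,\cdot\,,\X_{st})$ is defined for small $\omega(s,t)$ and is the identity outside a fixed compact set. It satisfies the first bound of Lemma~\ref{lem:sew} with $\alpha=1/p$. The second bound is Corollary~\ref{cor:action}, applied with
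\[
\lambda=\omega(s,t)^{1/p},\qquad z=\delta_\lambda^{-1}\X_{su},\qquad w=\delta_\lambda^{-1}\X_{ut},
\]
where $z$ and $w$ stay bounded. Lemma~\ref{lem:sew} thus gives local existence, uniqueness and continuous dependence. As for ordinary differential equations, the maximal solutions then form a local flow. Morphisms are locally Lipschitz, so by \eqref{eq:Enat} they map solutions to solutions. This is naturality.

Replacing $\Sigma$ by $\lambda\Sigma$ amounts to replacing $\X$ by $\delta_\lambda\X$, which is controlled by $\lambda^p\omega$ with unchanged constants. By Lemma~\ref{lem:sew}, the solution of the cut-off system from $(s,y)$ moves by $O(\lambda\,\omega(s,t)^{1/p})$ as long as this quantity is small. This gives the lifespan property.

On $U_N$ the path $t\mapsto\X_{st}$ is a solution, since $E(\X_{su},\X_{ut})=\X_{st}$. On $U_n$ with $n>N$ we have $E(0,\X_{st})=\X_{st}$, so Lemma~\ref{lem:sew} gives $S^{\le n}_{st}=\X_{st}+O(\omega(s,t)^\theta)$.
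\end{proof}

\begin{prop}[Criterion in terms of the signature]\label{prop:criterion}
Suppose that the signature of a solution theory $\Phi$ satisfies $|S^j_{st}|\lesssim\omega(s,t)^{j/p}$ for $j\le N$. Suppose also that for each $j>N$ there is a $\theta_j>1$ with $|S^j_{st}|\lesssim\omega(s,t)^{\theta_j}$. Then $\X=S^{\le N}$ is a $p$-rough path and $\Phi=\Phi^{\X}$.
\end{prop}
\begin{proof}
The first claim follows from Proposition~\ref{prop:signature}. Let $\widetilde S$ be the signature of $\Phi^{\X}$, which agrees with $S$ up to level $N$. Suppose that they agree below some level $j>N$. By Chen's identity and Proposition~\ref{prop:group}, $S^j_{st}-\widetilde S^j_{st}$ is additive in $(s,t)$. It is bounded by a multiple of a power of $\omega(s,t)$ with exponent greater than $1$, so it vanishes. By induction $S=\widetilde S$, and Theorem~\ref{thm:rigid} applies.
\end{proof}

\begin{thm}[Classification of solution theories]\label{thm:branched}
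In each of the three classes, $\X\mapsto\Phi^{\X}$ is a bijection from the $p$-rough paths in $G_N$ onto the solution theories with the $p$-lifespan property. In particular, the flat solution theories with this property are exactly the theories of RDEs driven by branched $p$-rough paths.
\end{thm}
\begin{proof}
By Proposition~\ref{prop:RDE}, the map is well defined and injective. Let $\Phi$ have the $p$-lifespan property. Apply it to the restriction of $U_n$ to the open unit ball, with $y=0$. The solution of $\lambda U_n$ from $(s,0)$ is $\delta_\lambda S^{\le n}_{st}$. Hence $|\delta_\lambda S^{\le n}_{st}|<1$ whenever $\lambda^p\omega(s,t)\le c_n$. Taking equality in the last condition gives $|S^j_{st}|\lesssim\omega(s,t)^{j/p}$ for all $j\le n$. Since $n$ is arbitrary, Proposition~\ref{prop:criterion} applies.
\end{proof}

We now take the class to be the torsion-free or the general one, and mark objects of the flat class with $\flat$. Setting all $\sfG_k$ to zero defines a graded surjection $\pi\colon\A\to\A^\flat$. A \emph{transfer principle} for a branched $p$-rough path $\X$ is a solution theory on the chosen class that has the $p$-lifespan property and restricts to $\Phi^{\X}$ on flat systems.

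\begin{cor}[Classification of transfer principles]\label{cor:transfer}
The transfer principles for $\X$ are in bijection with the $p$-rough paths $\widehat\X$ in $G_N$ such that $\pi\widehat\X=\X$. There is always at least one. For $d\ge2$, there is exactly one if and only if $p<3$ in the torsion-free class, and if and only if $p<2$ in the general class.
\end{cor}
\begin{proof}
On a flat system $F_y$ factors through $\pi$, so $\Phi^{\widehat\X}$ restricts to $\Phi^{\pi\widehat\X}$. Here $\pi\colon U_N\to U_N^\flat$ is a morphism, and hence a group homomorphism by \eqref{eq:Enat}. The first claim now follows from Theorem~\ref{thm:branched}.

For existence we use the same fact as \cite{BC19}. The Lie algebra of $G^\flat_N$ is the degree $N$ truncation of the Lie algebra of trees, which is free on a set of homogeneous generators \cite{Foi02,Cha10}. Lifting the generators to elements of $\A$ of the same degree defines a graded Lie algebra section of $\pi$. It integrates to a homomorphism $G_N^\flat\to G_N$ that commutes with dilations, and this homomorphism maps $\X$ to a lift.

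The kernel of $\pi$ is spanned by the expressions that contain some $\sfG_k$, so it vanishes in degree $1$. In the torsion-free class $\sfG_0$ is both symmetric and alternating, so the kernel also vanishes in degree $2$. This proves uniqueness in the stated ranges.

The kernel is nonzero in every other degree. To see this, consider the jet algebra on $\R^2$ with $\sff_{1,0}=e_1$, $\sff_{2,0}=e_2$ and $\sff_{1,1}=\id$, whose only other nonzero operation is
\[
\sfG_1(x;v,w)=2\langle v,w\rangle x-\langle x,v\rangle w-\langle x,w\rangle v,\qquad\text{respectively}\qquad\sfG_0(v,w)=\det(v,w)e_1.
\]
The expression $\sfG_1(\sff_{1,0};\sff_{2,0},\sff_{2,0})$, respectively $\sfG_0(\sff_{1,0},\sff_{2,0})$, is nonzero in this algebra, and remains so after any number of applications of $\sff_{1,1}$. Finally, let $w\ne0$ lie in the kernel in degree $N$. If $\widehat\X$ is a lift, then by Proposition~\ref{prop:group} so is $\widehat\X_{st}+\omega(s,t)w$.
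\end{proof}

\begin{expl}[Transfer principles for $3\le p<4$]
Consider the torsion-free class. Two lifts of $\X$ agree in degrees $1$ and $2$, and their difference in degree $3$ is additive. It takes values in the span of the $\sfG_1(\sff_{a,0};\sff_{b,0},\sff_{c,0})$. In normal coordinates $\sfG_1$ and the curvature tensor $R$ are linear combinations of one another, up to permutation of the arguments. So, starting from any one transfer principle, we obtain all others by adding to the Euler expansion a term
\[
\sum_{a,b,c}R(f_a,f_b)f_c\,(Y_s)\,(Z^{abc}_t-Z^{abc}_s),
\]
where $Z$ is an arbitrary path with $|Z_t-Z_s|\lesssim\omega(s,t)^{3/p}$. Covariance alone therefore cannot select a formula once $p\ge3$. A selection has to use further structure, such as the bracket relations of \cite{Fer25}.
\end{expl}

\section{A characterisation of geometric rough paths}\label{sec:geometric}

In this section we work in the flat class. The lifespan property is a quantitative assumption, and we now show that the chain rule allows it to be replaced by qualitative ones.

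\begin{defn}\label{def:three}
Let $\Phi$ be a solution theory.
\begin{description}
\item[Chain rule] $\Phi$ obeys the chain rule if naturality holds for all smooth maps $\varphi$ with $D\varphi\,f_a=f'_a\circ\varphi$, whether or not they are affine.
\item[Finite order] $\Phi$ has order at most $k$ if for every $n$ there is an $\varepsilon>0$ with the following property. For all smooth $f$ on the open unit ball $B\subset\R^n$ with $\|f\|_{C^k(B)}\le\varepsilon$, the solution from $(s,0)$ survives until $T$, for every $s$. It has finite order if this holds for some $k$.
\item[Finite variation] $\Phi$ has finite variation if every solution, restricted to a compact time interval, has finite $p$-variation for some $p$. The exponent may depend on the solution.
\end{description}
\end{defn}

The content of the second condition is only that $k$ is independent of $n$. Indeed, suppose that no $k$ worked in some dimension $n$. There would be vector fields $f^j$ with $\|f^j\|_{C^j(B)}\le2^{-j^2}$, each having a solution from $0$ that fails to survive. This contradicts Lemmas~\ref{lem:glue} and~\ref{lem:basic}(c,d).

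The proof of the theorem rests on two lemmas. The first says that in a theory of finite order the integral of a long product is small.

\begin{lem}[Trees with many branches]\label{lem:small}
Let $\Phi$ have order at most $k$, and let $\tau$ be a tree with $m$ vertices whose root has $\ell>k$ children. Then
\[
|S^\tau_{st}|\lesssim\Big(\sup_{s\le u\le t}|S^{\le m-1}_{su}|\Big)^{\ell-k}.
\]
\end{lem}
\begin{proof}
We use the Euclidean norm in tree coordinates. Since $S^\tau$ is bounded, it suffices to prove that $|S^\tau_{st}|\lesssim\rho^{\ell-k}$ whenever $0<\rho\le1$ and $\rho$ is at least the supremum in the statement.

Write $\tau=[\tau_1\cdots\tau_\ell]_b$ and $P(z)=z^{\tau_1}\cdots z^{\tau_\ell}$. Let $\varepsilon$ be the constant of Definition~\ref{def:three} for the space $\A_{m-1}\times\R$. Fix $\eta\in(0,1]$ such that $\eta f^U$ has $C^k$ norm at most $\varepsilon/2$ on the unit ball. Fix also $\chi\in C_c^\infty(\A_{m-1})$ equal to $1$ on the ball of radius $2$. For $K>0$ consider the vector fields on $\A_{m-1}\times\R$ given by
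\[
g_a(z,x)=\big(\eta f^U_a(z),\ \mathbf 1_{a=b}\,KP(z)\big),\qquad\widetilde g_a(z,x)=\big(\eta f^U_a(z),\ \mathbf 1_{a=b}\,K\chi(z/\rho)P(z)\big).
\]
Since $P$ is a monomial of degree $\ell$, we have $\|\chi(\cdot/\rho)P\|_{C^k}\lesssim\rho^{\ell-k}$. We may thus take $K=c\rho^{k-\ell}$, with $c>0$ independent of $\rho$, so that $\widetilde g$ has $C^k$ norm at most $\varepsilon$ on the unit ball. The solution for $\widetilde g$ from $(s,0)$ then stays in the unit ball.

By \eqref{eq:treesystem}, the linear map $z\mapsto(\delta_\eta z^{\le m-1},K\eta^{m-1}z^\tau)$ is a morphism from $U_m$ to the system $g$. So the solution for $g$ from $(s,0)$ is
\[
u\mapsto\big(\delta_\eta S^{\le m-1}_{su},\ K\eta^{m-1}S^\tau_{su}\big).
\]
On $[s,t]$ it stays in the open set $\{|z|<2\rho\}$, where $g=\widetilde g$. By locality it is also the solution for $\widetilde g$. Hence $K\eta^{m-1}|S^\tau_{st}|<1$, which is the required bound.
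\end{proof}

Lemma~\ref{lem:small} gives no information on tall, thin trees. The second lemma shows that geometric signatures can be described without them.

\begin{lem}[Hall trees]\label{lem:hall}
There is a set $\mathcal H$ of trees with the following properties.
\begin{enumerate}
\item[(a)] If the root of $\sigma\in\mathcal H$ has $\ell$ children, then $|\sigma|\le2^\ell$.
\item[(b)] On $H_N$, each coordinate $z^\tau$ is a polynomial in the $z^\sigma$, $\sigma\in\mathcal H$. This polynomial is homogeneous of degree $|\tau|$ when $z^\sigma$ has weight $|\sigma|$.
\end{enumerate}
\end{lem}
\begin{proof}
Take a P.~Hall set on $d$ letters whose order is compatible with length, as in \cite{Sus86}. Each of its elements has a unique expression
\[
h=(h_\ell,(h_{\ell-1},\dots,(h_1,a)\dots)),
\]
where $a$ is a letter and the $h_i$ are Hall elements. By the definition of a Hall set, $h_i$ precedes the element $(h_{i-1},\dots,(h_1,a)\dots)$ with which it is bracketed, and so is no longer than it. The length at most doubles with each bracket, whence $|h|\le2^\ell$. Define recursively $\sigma_h=[\sigma_{h_1}\cdots\sigma_{h_\ell}]_a$, and let $\mathcal H$ be the set of these trees. This gives (a).

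Sussmann's theorem \cite{Sus86} states that the Chen series of a piecewise linear path $x$ is the ordered product, over the Hall set, of the exponentials $\exp(\xi_h[h])$. Here $[h]$ is the Lie monomial of $h$, and $\xi_h$ is a fixed positive multiple of $\int\xi_{h_1}\cdots\xi_{h_\ell}\,\dif x^a$. Thus $\xi_h$ is a fixed multiple of the iterated integral indexed by $\sigma_h$. Expanding the product writes each word-indexed iterated integral as a homogeneous polynomial in the $\xi_h$. By integration by parts, each tree-indexed integral is a linear combination of word-indexed integrals of the same degree. This gives (b).
\end{proof}

\begin{thm}[Converse to Lyons' theorem]\label{thm:geometric}
For a flat solution theory $\Phi$ the following are equivalent.
\begin{enumerate}
\item $\Phi=\Phi^{\X}$ for a geometric $q$-rough path $\X$, for some $q\ge1$ and some control.
\item $\Phi$ obeys the chain rule, has finite order and has finite variation.
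\end{enumerate}
More precisely, suppose that $\Phi$ obeys the chain rule, has order at most $k$, and that the single solution $t\mapsto S^{\le2^k}_{0t}$ has finite $p$-variation, where $p\ge1$. Then $(1)$ holds with $q=2^{k+\lfloor p\rfloor}p$.
\end{thm}
\begin{proof}
The implication $(1)\Rightarrow(2)$, with $k=\lfloor q\rfloor+1$, is the classical theory \cite{Lyo98}, \cite[Ch.~10]{FV10}; for geometric $\X$ the expansion \eqref{eq:davie} is the Euler expansion used there \cite{HK15}. We prove the last statement, which contains the converse.

\emph{Step 1: the signature is geometric.} The fields $f^U_a$ are left-invariant and tangent to the closed subgroup $H_N$, which is diffeomorphic to a vector space. Hence there are a flat system and a smooth closed embedding of it onto $H_N$ that relates its vector fields to the $f_a^U$. The chain rule and the argument of Lemma~\ref{lem:basic}(b) give $S^{\le N}_{st}\in H_N$ for all $N$.

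\emph{Step 2: all levels have the same regularity.} Let $\kappa(t)$ be the sum of $t$ and the $p$-th power of the $p$-variation of $S^{\le2^k}_{0\,\cdot}$ on $[0,t]$, and let $\omega$ be the associated control. We claim that for every $n$
\begin{equation}\label{eq:alllevels}
|S^{\le n}_{st}|\lesssim\omega(s,t)^{1/p}.
\end{equation}
For $n\le2^k$ this follows from $S^{\le n}_{st}=(S^{\le n}_{0s})^{-1}\star S^{\le n}_{0t}$, because $(z,w)\mapsto z^{-1}\star w$ is smooth and vanishes on the diagonal. Now let $n>2^k$, and assume \eqref{eq:alllevels} for $n-1$. By Lemma~\ref{lem:hall}(a), the root of any $\sigma\in\mathcal H$ with $n$ vertices has more than $k$ children. Lemma~\ref{lem:small} then gives $|S^\sigma_{st}|\lesssim\omega(s,t)^{1/p}$. By Step 1 and Lemma~\ref{lem:hall}(b), the same bound holds for every tree with $n$ vertices.

\emph{Step 3: high levels are more regular.} Put $\theta=(\lfloor p\rfloor+1)/p>1$, and let the root of $\sigma\in\mathcal H$ have $\ell$ children. If $\ell>k+\lfloor p\rfloor$, then Lemma~\ref{lem:small} and \eqref{eq:alllevels} give $|S^\sigma_{st}|\lesssim\omega(s,t)^\theta$. Otherwise $|\sigma|\le2^{k+\lfloor p\rfloor}=q/p$, and \eqref{eq:alllevels} gives $|S^\sigma_{st}|\lesssim\omega(s,t)^{|\sigma|/q}$. Thus
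\begin{equation}\label{eq:final}
|S^\tau_{st}|\lesssim\omega(s,t)^{\min(|\tau|/q,\,\theta)}
\end{equation}
holds for all $\tau\in\mathcal H$. The function $j\mapsto\min(j/q,\theta)$ is subadditive, so Lemma~\ref{lem:hall}(b) extends \eqref{eq:final} to all trees.

The exponent in \eqref{eq:final} equals $|\tau|/q$ when $|\tau|\le\lfloor q\rfloor$, and exceeds $1$ otherwise. Proposition~\ref{prop:criterion} gives $\Phi=\Phi^{\X}$ with $\X=S^{\le\lfloor q\rfloor}$, and $\X$ is geometric by Step 1.
\end{proof}

Step 1 also shows that the theories of Theorem~\ref{thm:branched} obey the chain rule only if their rough path is geometric. Moreover, the chain rule passes to the limits of Example~\ref{ex:limits}. So if the equations driven by a sequence of smooth paths converge in that sense, and the limit has finite order and finite variation, then the limit is driven by a geometric rough path. No bound on the approximating paths is needed.

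\begin{expl}[None of the three conditions can be dropped]\label{ex:sharp}
Each of the following theories satisfies two of the conditions and is not given by any branched rough path.

\emph{(i) Without finite variation.} Let $x$ be a continuous real path whose $p$-variation is infinite for every $p$. Following \cite{Dos77,Sus78}, let $\Phi_{st}$ be the flow of $f_1$ at time $x_t-x_s$, for as long as this is defined. This theory obeys the chain rule and has order $0$, but its first level $S^1$ has no finite variation.

The other two examples have the form $\dot Y=\sum_jF_Y(w_j)$ with $w_j\in\A^j$. Their solutions are smooth, and $S^j_{st}=(t-s)w_j+O((t-s)^2)$. For a theory $\Phi^{\X}$ and large $j$, Proposition~\ref{prop:RDE} implies that $\sum|S^j_{t_it_{i+1}}|\to0$ along partitions of vanishing mesh. So these theories are not of that form when infinitely many $w_j$ are nonzero.

\emph{(ii) Without the chain rule.} The equation $\dot Y=e^{Df_1(Y)}f_1(Y)$ is natural under affine maps and has order at most $1$. Here $w_j$ is the ladder tree with $j$ vertices divided by $(j-1)!$.

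\emph{(iii) Without finite order.} Let $d\ge2$. For each $n$ and all large $j$ there is a nonzero Lie polynomial of degree $j$ in $f_1,f_2$ that vanishes for all vector fields on $\R^n$. We recall the counting argument of \cite{KKM90}. The components of such a Lie polynomial are polynomials in the $\partial^\beta f^i_a$, homogeneous of weight $2j-1$ when $\partial^\beta f^i_a$ has weight $|\beta|+1$. There are $O(m^{n-1})$ variables of weight $m$, so the dimension of this space of polynomials grows subexponentially in $j$. The degree $j$ part of the free Lie algebra on two letters has dimension asymptotic to $2^j/j$, and the claim follows.

Choose such identities $P_n$ with strictly increasing degrees. Each $P_n$ also vanishes in dimensions below $n$. Hence $\dot Y=\sum_nP_n(f_1,f_2)(Y)$ is a finite sum in each dimension, and defines a theory that obeys the chain rule.
\end{expl}

\section{Random solution theories}\label{sec:random}

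Stochastic methods solve each equation outside a null set that depends on the equation. Accordingly, we define a \emph{random solution theory}, on any of the three classes, to be an assignment of a local flow $\Phi^\Sigma$ to each system and each point of a probability space, such that naturality holds almost surely for each morphism. The null set may depend on the morphism.

\begin{thm}[Almost sure rigidity]\label{thm:random}
The conclusions of Proposition~\ref{prop:signature} hold almost surely for a random solution theory. If two such theories have almost surely the same signature, then for each system their flows agree almost surely. In particular, suppose that the signature almost surely satisfies the bounds of Proposition~\ref{prop:criterion}, where $p$ and $\omega$ may be random. Then each $\Phi^\Sigma$ is almost surely the flow of the RDE driven by the random rough path $S^{\le\lfloor p\rfloor}$.
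\end{thm}
\begin{proof}
Sections~\ref{sec:theories} and~\ref{sec:rigid} use naturality for single morphisms, and for morphisms $\varphi_u\colon\Sigma_u\to\Sigma'_{g(u)}$ between two families, with $\varphi_u$ and $g(u)$ smooth in $u$. We first show that each use of the second kind costs only one null set.

Given a family, naturality holds almost surely for the inclusions of a countable dense set of slices. These slices are then invariant under the flow of the total system, and by continuity so are all slices. We take the restrictions of the total flow as the flows of the $\Sigma_u$. For each fixed $u$ this changes nothing almost surely, and for a constant family it changes nothing for all $u$ simultaneously. Lemma~\ref{lem:basic}(c) now holds by construction.

Next, naturality for $\varphi_u$ holds almost surely for all $u$ in a countable dense set. Take any $u$, and suppose that a solution of $\Sigma_u$ survives until $t$. The solutions with nearby parameters do so too. By continuity, its image under $\varphi_u$ agrees on $[s,t]$ with the corresponding solution of $\Sigma'_{g(u)}$ for as long as the latter survives. By Lemma~\ref{lem:basic}(a), the latter survives until $t$.

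It remains to count. Proposition~\ref{prop:signature} uses countably many morphisms and families. So does Proposition~\ref{prop:expansion} for a fixed system and point. In Step 2 of Theorem~\ref{thm:rigid}, continuity allows us to restrict $y$ to a countable dense set. In Step 3, countably many balls cover $M$, and each requires one sequence of polynomial systems. This proves the first two statements. For the third, compare $\Phi$ with the pathwise RDE theory as in Proposition~\ref{prop:criterion}.
\end{proof}

For such a theory the null sets can therefore be removed for all equations at once. As an application we determine the calculi for Brownian motion that share its symmetries. Call a measurable random solution theory \emph{Brownian} if the following hold.
\begin{itemize}
\item $S^1_{st}=W_t-W_s$ for a standard Brownian motion $W$.
\item For each $N$, the process $S^{\le N}_{0\,\cdot}$ has stationary independent increments $S^{\le N}_{st}$.
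\item For each $N$ and $0<\lambda\le1$, the processes $\delta_\lambda S^{\le N}_{0t}$ and $S^{\le N}_{0,\lambda^2t}$ have the same law.
\end{itemize}
The last two conditions hold, for example, if each flow over $[s,t]$ is a time-homogeneous function of the increments of $W$ in $[s,t]$, and rescaling time by $\lambda^2$ has the same effect in law as multiplying $f$ by $\lambda$.

\begin{cor}[Brownian solution theories]\label{cor:BM}
For every Brownian solution theory there is a unique $c\in\A^2$ such that each $\Phi^\Sigma$ is almost surely the flow of the Stratonovich equation
\begin{equation}\label{eq:strat}
\dif Y=\sum_af_a(Y)\circ\dif W^a+F_Y(c)\,\dif t.
\end{equation}
There is exactly one Brownian theory all of whose solutions are $\nabla$-martingales, namely It\^o's, with $F(c)=-\frac12\sum_a\nabla_{f_a}f_a$.
\end{cor}
\begin{proof}
A continuous process $Z$ in a Lie group, starting at the identity and with stationary independent increments $Z_s^{-1}Z_t$, solves $\dif Z=Z\circ\dif L$ for a unique Brownian motion with drift $L$ in the Lie algebra. Group homomorphisms act on $L$ through their differentials \cite{Hun56,HDL86}. Apply this to $S^{\le N}_{0\,\cdot}$. The processes $\delta_\lambda L_t$ and $L_{\lambda^2t}$ have the same law. This forces the martingale part of $L$ to lie in $\A^1$ and its drift to lie in $\A^2$. By consistency under truncation, $L_t=W_t+ct$ with the same $c$ for all $N\ge2$. So $S^{\le N}_{0\,\cdot}$ solves \eqref{eq:strat} on $U_N$, and it determines $c$.

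The flows of \eqref{eq:strat} can be realised as RDE flows driven by the Stratonovich lift of $(W_t,t)$ \cite{FV10}. They form a random solution theory, because morphisms relate the fields $F(c)$. This theory has signature $S$, so Theorem~\ref{thm:random} gives the first claim.

Put $c_0=-\frac12\sum_a\sff_{a,1}(\sff_{a,0})$, so that $F(c_0)=-\frac12\sum_a\nabla_{f_a}f_a$. The generator of \eqref{eq:strat} is $\frac12\sum_a\nabla^2_{f_a,f_a}+F(c-c_0)$. A solution is therefore a $\nabla$-martingale if and only if $F(c-c_0)$ vanishes along it \cite{E89}. On $U_2$ this field equals $c-c_0$ at the origin, which proves the second claim.
\end{proof}

\section{Conclusions and further directions}\label{sec:concl}

Iterated integrals determine every natural way of solving controlled differential equations, and the theories of Lyons and Gubinelli are singled out among these by properties of their solutions alone. Several questions remain.

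Example~\ref{ex:sharp} shows that there are solution theories beyond rough paths, and it would be desirable to describe intrinsically all the signatures that occur. The theory in Example~\ref{ex:sharp}(iii) still agrees with a rough path theory in each fixed dimension. We do not know whether this is true of every theory that obeys the chain rule and has finite variation.

Our driving signals take values in $\R^d$, whereas \cite{E90,Fer25} also allow the driver to live on a manifold. A classification in that setting would need an axiom for driving one equation by the solution of another. It would be interesting to know how much of the freedom in Corollary~\ref{cor:transfer} such an axiom removes.

Finally, one may ask whether the models of the theory of regularity structures admit a similar characterisation among solution theories for singular stochastic PDEs. Spatial nonlocality is an obstacle to the cutoff argument of Lemma~\ref{lem:small}.

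\end{document}
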